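# Streaming edge coloring with $\Delta^{1+\epsilon}$ colors: a short proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chechik, Chen and Zhang showed that a graph with $n$ vertices and maximum degree $\Delta$ can be edge-colored deterministically, in one pass and near-linear space, with $\tilde O(\Delta^{4/3+\epsilon})$ colors. We give a short, self-contained proof of a stronger theorem: $O(\Delta^{1+\epsilon})$ colors suffice, and each edge can be colored as soon as it arrives. The color of an edge is essentially the XOR of three hash values, one for its arrival time and one for each endpoint.

## 1. Introduction

The edges of a simple graph on the vertex set $[n]$, with maximum degree $\Delta$, arrive in arbitrary order. A *W-streaming* algorithm reads them once and writes a proper edge coloring to a write-only stream. It is *online* if it colors each edge before reading the next. Space is measured in words of $\Theta(\log n)$ bits unless bits are specified. Logarithms are binary.

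### Previous results

With $\tilde O(n)$ space, the following bounds on the number of colors were known.

- Behnezhad et al. [1] achieved $O(\Delta^2)$ with randomization. Charikar and Liu [2] gave a space–color trade-off, and Ansari, Saneian and Zarrabi-Zadeh [3] made it deterministic and online. Ghosh and Stoeckl [4] improved the trade-off for larger space.
- Saneian and Behnezhad [5], and independently Chechik, Mukhtar and Zhang [6], achieved $\tilde O(\Delta^{3/2})$ with randomization.
- Chechik, Chen and Zhang [7] proved the following theorem. To my knowledge it is the best previous bound, and theirs is its only proof.

> **Theorem ([7, Theorem 1.2]).** For every constant $\epsilon>0$, there is a deterministic W-streaming edge coloring algorithm that uses $O\big((\log\Delta)^{O(1/\epsilon)}(1/\epsilon)^{O(1/\epsilon^3)}\Delta^{4/3+\epsilon}\big)$ colors and $O\big(n(\log\Delta)^{O(1/\epsilon^4)}\big)$ space.

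They also give a randomized version with $(\log\Delta)^{O(1/\epsilon)}\Delta^{4/3+\epsilon}$ colors and $n(\log\Delta)^{O(1/\epsilon)}$ space in expectation [7, Theorem 1.1].

### What is new

**Theorem 1.** *For every constant $\epsilon\in(0,1]$, there is a deterministic online edge coloring algorithm that uses $O(\Delta^{1+\epsilon})$ colors and $O\big(n(\log\Delta)^{O(1/\epsilon)}\big)$ space.*

The single case $\epsilon=1/3$ implies both theorems of [7], for every value of their parameter.

The proof is also much simpler. The proof in [7] reduces to bipartite graphs and then balances two different algorithms. One maintains a family of forests with marked nodes and nested color packages, and runs online matching in expanders. The other uses the algebraic structure of multiplicity codes. Here there is one coloring rule, which works directly on general graphs. Its analysis consists of a union bound (Lemma 2), a cancellation (Lemma 3) and a count (Lemma 4). No outside result is used.

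Like the theorems of [7], Theorem 1 makes no claim about running time. Its algorithm begins by finding a hash table by exhaustive search, within the space bound. Section 6, which is not needed for Theorem 1, gives a variant with $\Delta^{1+o(1)}$ colors and a deterministic polynomial-time variant.

### The idea

Cut the stream into blocks, and give each block a binary *clock word*. A vertex $v$ *guards* some bit positions, on which the current clock word differs from those of the relevant earlier blocks. It can then XOR the clock word with any word supported on the other positions, called a *port*, without colliding with its past. Ports separate the edges at $v$ within one block. If $v$ has many edges per block, then it is active in few blocks. It therefore guards few positions and has many ports, exactly when it needs them.

The difficulty is that an edge $uv$ must suit both endpoints. We simply let both add a port: $v$ adds a hash of $u$, and $u$ adds a hash of $v$. *Seen from $v$, a hash of $v$ is a constant*, so it does not disturb the bookkeeping of $v$. This is the main new ingredient.

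Several other ideas are borrowed. The hierarchy of time blocks, the classification of vertices by their activity at each scale, and the use of expanders come from [7], which builds on [6]. Vertex-dependent offsets and permutations appear in [4, 5]. Coloring a constant fraction of the edges and repeating appears in [6].

## 2. Parameters and a hash table

For now, assume that a degree bound $\Delta$ with $2\le\Delta\le n$ is known. Set

$$
\lambda=\lfloor\log\Delta\rfloor+1,\qquad \eta=\frac1{8\lambda^3},\qquad c=\Big\lceil\log\frac6\eta\Big\rceil,\qquad D=\frac{3\lceil\log n\rceil}{\eta},\qquad b=\Big\lceil\frac{52c}{\epsilon}\Big\rceil,\qquad B=2^b .
$$

We will use $D$ hash functions, with collision rate $\eta$ and $c=O(\log\lambda)$ spare bits. The block hierarchy will have branching factor $B=\lambda^{O(1/\epsilon)}$.

The greedy algorithm uses $2\Delta-1$ colors and $O(n\Delta)$ bits, by keeping one bit per vertex and color. This proves Theorem 1 when $\Delta\le\max\{B,D\}$, so assume $\Delta>\max\{B,D\}$. Let $h$ be the least integer with $DB^h\ge\Delta$. Then

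$$
DB^h<B\Delta,\qquad 1\le h\le\lceil\log_B\Delta\rceil\le\min\{\lambda,\ 2\log_B\Delta\}. \tag{1}
$$

Our binary words will have length

$$L=h(b+c+1)+2c .$$

A *table* is a list of functions $H_1,\dots,H_D:[n]\to\{0,1\}^L$. Write $H_j^\ell(x)$ for the first $\ell$ bits of $H_j(x)$. For $S\subseteq[n]$, call a pair $(x,j)\in S\times[D]$ an *$\ell$-repeat of $S$* if $H_j^\ell(x)=H_j^\ell(y)$ for some $y\in S$ with $y<x$. The next lemma is the standard existence argument for lossless expanders.

**Lemma 2.** *There is a table in which every nonempty $S\subseteq[n]$ has at most $\eta D|S|$ $\ell$-repeats whenever $\log|S|+c\le\ell\le L$.*

*Proof.* Choose the table uniformly at random. Fix $S$ of size $s$. It suffices to treat the least admissible $\ell$, since longer prefixes have no more repeats. Reveal the $Ds$ values $H_j(x)$ in increasing order of $x\in S$. Given the earlier values, each is a repeat with probability at most $s/2^\ell\le\eta/6$. So the probability of at least $r=\eta Ds=3s\lceil\log n\rceil$ repeats is at most

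$$
\binom{Ds}{r}\Big(\frac\eta6\Big)^r\le\Big(\frac{\mathrm e}{6}\Big)^r\le 2^{-r}\le n^{-3s}.
$$

There are at most $n^s$ sets of size $s$, and $\sum_{s\ge1}n^{-2s}<1$. ∎

Before reading the stream, the algorithm finds the lexicographically first such table by enumerating all tables and all sets $S$. This takes $O(nDL)$ bits.

## 3. One stage of the algorithm

A *stage* reads a stream of distinct edges of maximum degree at most $\Delta$, and immediately colors or rejects each edge. In this section and the next, degrees count all the edges that the stage reads, colored or not.

**Blocks.** Cut the stream into *$0$-blocks* of $nD$ consecutive edges. For $i\in[h]$, group the $(i-1)$-blocks into *$i$-blocks*, each consisting of $B$ consecutive *children* numbered $1,\dots,B$. The last block at each level may be incomplete.

For an arriving edge $e$, let $P_0\subseteq\dots\subseteq P_h$ be the blocks containing it. Let $t_i\in[B]\subseteq[n]$ be the number of $P_{i-1}$ as a child of $P_i$.

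**Clock.** For $j\in[D]$, the clock word of $e$ is the concatenation of $h$ *fields*, padded with zeros to length $L$:

$$
\omega_j(e)=H_j^{b+c}(t_1)\;H_j^{b+c}(t_2)\cdots H_j^{b+c}(t_h)\;0\cdots0 .
$$

It is the same for all edges of a $0$-block.

**Profiles.** Let $v$ be an endpoint of $e$. Let $d_i$ be the number of edges at $v$ in $P_i$, up to and including $e$. The *profile* of $v$ at $e$ is

$$k=(k_0,\dots,k_h),\qquad k_i=\lfloor\log d_i\rfloor .$$

Thus $0\le k_0\le\dots\le k_h<\lambda$. Since $d_i$ increases by one with each edge at $v$ in $P_i$,

$$
\text{in one $i$-block, at most $2^p$ edges at $v$ have $k_i=p$.} \tag{2}
$$

**Ports.** For each $i\in[h]$, a profile $k$ *guards* the first

$$\ell_i(k)=\min\{b,\ k_i-k_{i-1}+1\}+c$$

positions of field $i$. Let $f(k)=L-\sum_i\ell_i(k)$ be the number of unguarded positions. We have $\sum_i\ell_i(k)\le h(b+c)$. By telescoping, we also have $\sum_i\ell_i(k)\le k_h-k_0+h(c+1)$. Since $k_h\le\log\Delta\le\log D+hb$, these two bounds give

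$$
f(k)\ \ge\ \max\{0,\ k_0-\log D\}+2c. \tag{3}
$$

For a vertex $x$, the *port* $\pi_j(x,k)\in\{0,1\}^L$ is zero on the positions guarded by $k$, and spells $H_j^{f(k)}(x)$ on the others.

**Candidate colors.** Give each vertex $x$ the short *tag* $\tau_j(x)=H_j^{c+1}(x)$. Let $e=uv$, and let $k^u,k^v$ be the profiles of $u,v$ at $e$. The $j$-th candidate color of $e$ is the triple

$$
\boxed{\ \chi_j(e)=\Big(\,j,\ \ \big\{(\tau_j(u),k^u),\,(\tau_j(v),k^v)\big\},\ \ \omega_j(e)\oplus\pi_j(u,k^v)\oplus\pi_j(v,k^u)\Big).\ }
$$

The middle entry is an unordered set. The tags serve only to tell which profile belongs to which endpoint.

**The rule.** The pair $(e,j)$ *passes at the endpoint $v$* if the following three tests hold, where $k=k^v$.

- **(A)** $\tau_j(u)\ne\tau_j(v)$.
- **(B)** For every $i\in[h]$ and every $t<t_i$ such that child $t$ of $P_i$ contains at least $2^{k_{i-1}}$ edges at $v$, we have $H_j^{\ell_i(k)}(t)\ne H_j^{\ell_i(k)}(t_i)$.
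- **(C)** No earlier edge at $v$ in $P_0$ received the color $\chi_j(e)$.

The stage gives $e$ the color $\chi_j(e)$ for the least $j$ such that $(e,j)$ passes at both endpoints. If there is no such $j$, it rejects $e$.

## 4. Analysis of a stage

**Lemma 3.** *Let $e=uv$, and let $k$ be the profile of $v$ at $e$. Suppose that $(e,j)$ satisfies (A) and (B) at $v$, and that an earlier edge $e'=u'v$ received the color $\chi_j(e)$. Then $e'$ lies in the same $0$-block as $e$, the profile of $v$ at $e'$ is $k$, and $H_j^{f(k)}(u)=H_j^{f(k)}(u')$.*

*In particular, by test (C), the stage's coloring is proper.*

*Proof.* The first entry of the color shows that $\chi_j(e')=\chi_j(e)$. By (A), exactly one pair in the second entry carries the tag $\tau_j(v)$. Hence $v$ has profile $k$ at both edges, and $u$ at $e$ has the same profile $k'$ as $u'$ at $e'$. Both third entries therefore contain the term $\pi_j(v,k')$. Cancelling it gives

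$$
\omega_j(e)\oplus\pi_j(u,k)=\omega_j(e')\oplus\pi_j(u',k). \tag{4}
$$

Both ports in (4) vanish on the positions guarded by $k$, so the two clock words agree there.

Suppose $e'\notin P_0$. Since $nDB^h\ge n\Delta$, the block $P_h$ contains the whole stream. Let $i\ge1$ be least with $e'\in P_i$. Then $e'$ lies in a child $t<t_i$ of $P_i$. This child contains at least $2^{k_{i-1}}$ edges at $v$, because $v$ has profile $k$ at $e'$. By (B), the two clock words differ on a guarded position of field $i$, a contradiction.

So $e'\in P_0$. The clock words are then equal, and (4) gives $\pi_j(u,k)=\pi_j(u',k)$. ∎

**Lemma 4.** *A stage rejects at most half of the edges it reads.*

*Proof.* Fix a vertex $v$. We count the pairs $(e,j)$, with $e$ incident to $v$, that fail at $v$.

*Failures of (A).* Apply Lemma 2 to the two endpoints of an edge. At most $2\eta D$ values of $j$ give them equal tags. So there are at most $2\eta D\deg(v)$ failures.

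*Failures of (B).* Fix $i\in[h]$, an $i$-block $P$, and integers $0\le p\le p'<\lambda$. Let $F$ be the set of edges at $v$ in $P$ at which the profile of $v$ has $(k_{i-1},k_i)=(p,p')$, and suppose $F\ne\emptyset$. At level $i$, all these edges use the prefix length $\ell=\min\{b,p'-p+1\}+c$.

Let $S\subseteq[B]$ be the set of children of $P$ that contain at least $2^p$ edges at $v$ just after the last edge of $F$ arrives. At that moment $v$ has fewer than $2^{p'+1}$ edges in $P$. Hence

$$|S|\,2^p<2^{p'+1}\qquad\text{and}\qquad |S|\,2^p\le\deg_P(v).$$

The first inequality and $|S|\le B$ give $\log|S|+c\le\ell$, so Lemma 2 applies to $S$.

Suppose $e\in F$ and $(e,j)$ fails (B) at level $i$. Both the child $t_i$ containing $e$ and the offending child $t<t_i$ belong to $S$. Thus $(t_i,j)$ is an $\ell$-repeat of $S$. By (2), each child contains at most $2^p$ edges of $F$. So the number of these failures is at most

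$$\eta D|S|\cdot2^p\le\eta D\deg_P(v).$$

Sum over $P$, then over the at most $\lambda^3$ choices of $(i,p,p')$. There are at most $\lambda^3\eta D\deg(v)$ failures.

*Failures of (C) alone.* Fix a $0$-block and a profile $k$. Let $U$ be the set of vertices $u$ such that $uv$ lies in this block and $v$ has profile $k$ at $uv$. Suppose $U\ne\emptyset$. By (2), $|U|\le2^{k_0}$. Define

$$Z=\big\{\big(j,H_j^{f(k)}(u)\big):\ u\in U,\ \text{and } uv \text{ received the color }\chi_j(uv)\big\},$$

so that $|Z|\le|U|$. Call $(u,j)\in U\times[D]$ a *hit* if $(j,H_j^{f(k)}(u))\in Z$. By Lemma 3, if $u\in U$ and $(uv,j)$ fails only (C) at $v$, then $(u,j)$ is a hit.

Let $s=\lceil|U|/(\eta D)\rceil\le|U|$. Then

$$s\le\max\{1,\ 2|U|/(\eta D)\}\le\max\{1,\ 2^{k_0+c}/D\},$$

so $\log s+c\le f(k)$ by (3). Take any $S\subseteq U$ of size $s$. The hits in $S\times[D]$ that are not $f(k)$-repeats of $S$ correspond to distinct elements of $Z$. By Lemma 2, the number of hits in $S\times[D]$ is therefore at most

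$$|Z|+\eta Ds\le2\eta Ds.$$

Averaging over all such $S$ shows that $U\times[D]$ contains at most $2\eta D|U|$ hits. Sum over blocks and profiles. There are at most $2\eta D\deg(v)$ failures.

*Total.* At most $(\lambda^3+4)\eta D\deg(v)\le D\deg(v)/4$ pairs fail at $v$. If the stage reads $m$ edges, then at most $Dm/2$ pairs $(e,j)$ fail at some endpoint. Each rejected edge accounts for $D$ of them. ∎

## 5. Proof of Theorem 1

Run $\lambda$ stages with disjoint palettes. The first reads the input, and each stage immediately passes the edges it rejects to the next. By Lemma 4, at most $n\Delta/2^\lambda<n$ edges are rejected by the last stage. Store these edges, and color them greedily on arrival with $2\Delta-1$ new colors. The algorithm is deterministic and online, and its coloring is proper by Lemma 3.

**Colors.** There are $2^{c+1}$ tags and at most $\lambda^{h+1}$ profiles. Using $\lambda\le2^c$ and (1), the number of colors available to all the stages is at most

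$$
\lambda\cdot D\cdot\big(2^{c+1}\lambda^{h+1}\big)^2\cdot2^L\ \le\ DB^h\,2^{13hc}\ \le\ B\Delta\cdot\Delta^{26c/b}\ \le\ B\Delta^{1+\epsilon/2}. \tag{5}
$$

Since $B=\lambda^{O(1/\epsilon)}$, this is $O(\Delta^{1+\epsilon})$. Since $B<\Delta$, (5) also shows that $L=O(\lambda)$ and that a color takes $O(\lambda)$ bits.

**Space.** The table takes $O(nD\lambda)$ bits. Besides its position in its stream, each stage stores two things.

1. For each vertex and each $i\in[h]$, it stores the degree of the vertex in each child of the current $i$-block. These counters determine the profiles and test (B). They take $O(nhB\lambda)$ bits.
2. For each vertex, it stores the colors used at that vertex in the current $0$-block. These determine test (C). The lists hold at most $2nD$ colors in total. They are written in vertex order with separators, so no vertex names are stored. They take $O(nD\lambda)$ bits.

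Including the final greedy step, the total is $O(nB\lambda^3+nD\lambda^2)$ bits. As $D=O(\lambda^3\log n)$, this is $n\lambda^{O(1/\epsilon)}$ words.

**Unknown $\Delta$.** Use the standard doubling argument. Maintain all degrees and a guess $\min\{2^i,n\}$, starting with $i=1$. When an arriving edge makes some degree exceed the guess, increment $i$ and restart from that edge with new colors. The color bounds sum geometrically, and the last guess is at most $2\Delta$. ∎

## 6. Two variants

The first variant uses the vertex-grouping idea of Ghosh and Stoeckl [4].

**Theorem 5.** *There is a deterministic online edge coloring algorithm that uses $\Delta\cdot2^{O(\sqrt{\log\Delta\log\log\Delta})}$ colors and $O(n\log^5\Delta)$ space.*

*Proof.* For bounded $\Delta$, use the greedy algorithm. Otherwise take $b=\lceil\sqrt{\log\Delta\log\log\Delta}\,\rceil$ and $B=2^b<\Delta$. Define $\lambda,\eta,c,D,h,L$ with $\Delta'=B\Delta$ in place of $\Delta$. If $\Delta\le D$, again use the greedy algorithm.

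Partition the vertices into $\lceil n/B\rceil$ groups of size at most $B$. In the definition of profiles and in test (B), count the edges touching the group of $v$ instead of the edges at $v$. These counts are at most $\Delta'$.

Facts (2) and (3), Lemma 3, and the counts for (A) and (C) hold with the same proofs. For a given edge, test (B) now depends only on the endpoint's group, so we count its failures once per group. The same argument bounds them by $\lambda^3\eta D$ times the number of edges touching the group. These numbers sum to at most $2m$, so Lemma 4 still holds.

The counters now take $O(nh\lambda)$ bits per stage. Hence the total space is $O(nD\lambda^2)$ bits, which is $O(n\log^5\Delta)$ words. As in (5), the stages use at most $B\Delta'2^{13hc}$ colors. Both $b$ and $hc$ are $O(\sqrt{\log\Delta\log\log\Delta})$. ∎

The second variant replaces the exhaustive search by an explicit table.

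**Theorem 6.** *For every constant $\epsilon\in(0,1]$, there is a deterministic polynomial-time online edge coloring algorithm that uses $O(\Delta^{1+\epsilon})$ colors and $n(\log n)^{O(1/\epsilon^3)}$ space.*

*Proof.* We use the following theorem of Guruswami, Umans and Vadhan [8, Theorem 3.3].

> Let $E\in\mathbb F_q[Y]$ be irreducible of degree $a$, and let $\beta\ge2$ and $\mu\ge1$ be integers. For a polynomial $g$ of degree less than $a$, put $g_i=g^{\beta^i}\bmod E$. If $S$ is a set of at most $\beta^\mu$ such polynomials, then there are at least $\big(q-(a-1)(\beta-1)\mu\big)|S|$ distinct tuples $(y,g_0(y),\dots,g_{\mu-1}(y))$ with $g\in S$ and $y\in\mathbb F_q$.

Keep $\lambda$ and $\eta$. Put

$$r=\lceil4/\epsilon\rceil,\quad \alpha=1+1/r,\quad \rho=\big\lceil\log(6\lceil\log n\rceil^2/\eta)\big\rceil,\quad \beta=2^{r\rho},\quad q=2^{(r+1)\rho},\quad a=\lceil\log_q n\rceil,$$

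and redefine $D=q$ and $c=\log q$. Since $q^a\le qn$, a polynomial $E$ can be found by trial division in polynomial time. Identify $[D]$ with $\mathbb F_q$, and the elements of $[n]$ with distinct polynomials of degree less than $a$. Let $H_y(g)$ be the first $L$ bits of the sequence $g_0(y),g_1(y),\dots$.

For nonempty $S\subseteq[n]$, take $\mu=\max\{1,\lceil\log_\beta|S|\rceil\}$. Then $\mu\log q\le\alpha\log|S|+c$. Also $a,\mu\le\lceil\log n\rceil$, so $a\beta\mu\le\eta q$. Thus this table satisfies the conclusion of Lemma 2 whenever $\alpha\log|S|+c\le\ell\le L$.

To compensate for the factor $\alpha$, use tags of $c+2$ bits, fields of $\lceil\alpha b\rceil+c$ bits, and

$$\ell_i(k)=\big\lceil\alpha\min\{b,\ k_i-k_{i-1}+1\}\big\rceil+c,\qquad L=h\big(\lceil\alpha b\rceil+c+3\big)+3c .$$

Inequality (3) becomes $f(k)\ge\alpha\max\{0,k_0-\log D\}+3c$. This is at least $\alpha\log s+c$ for the number $s$ in Lemma 4. So all three applications of Lemma 2 remain valid, and Lemmas 3 and 4 hold as before.

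As in (5), the stages use at most $(B\Delta)^\alpha\Delta^{O(c/b)}$ colors. Choose $b=\Theta(c/\epsilon)$, with $b\ge c$, large enough that this is at most $B^2\Delta^{1+\epsilon/2}$. Since $c=O(\epsilon^{-1}\log\log n)$, we have $D\le B=(\log n)^{O(1/\epsilon^2)}$.

If $\Delta>B^{4/\epsilon}$, the algorithm uses $O(\Delta^{1+\epsilon})$ colors and $O(nB\lambda^3)$ bits. Otherwise use the greedy algorithm, which takes $n(\log n)^{O(1/\epsilon^3)}$ bits. Every step runs in polynomial time. ∎
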